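\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbb}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Fl}{{\mathbb F}_\ell}
\newcommand{\Zl}{{\mathbb Z}_\ell}
\newcommand{\Gd}{{\widehat G}}
\newcommand{\gd}{{\widehat{\mathfrak g}}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ta}{{}^\tau}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\bH}{\mathbf H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

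\title[The Arthur--Kottwitz formula for stacks of shtukas]{The Arthur--Kottwitz formula for the non-tempered cohomology of stacks of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compactly supported $\ell$-adic cohomology of stacks of shtukas for a split semisimple group, with arbitrary level and in arbitrary characteristic. We localize at an integral system of Hecke eigenvalues. In all degrees above those that a non-discrete Arthur parameter can reach, we prove that the cohomology has the form predicted by Arthur and Kottwitz: it is a sum over discrete Arthur parameters, and the cohomological degree is the weight of the Arthur $SL_2$. In these degrees it is therefore cuspidal, pure and semisimple. The geometric input is a vanishing theorem for costandard sheaves, which we prove without compactifying the stacks.
\end{abstract}

\maketitle

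\section*{Introduction}

Fix a finite field $\Fq$, a prime $\ell\nmid q$, and a curve $X$ over $\Fq$ which is smooth, projective and geometrically connected. Let $F$ be its function field, $N\subset X$ a finite subscheme and $\Gamma$ the Weil group of $U=X\smallsetminus N$. Let $G$ be a split connected semisimple group over $\Fq$, with dual group $\Gd$ over $E=\overline{\mb Q}_\ell$.

For a finite set $I$ and a representation $W$ of $\Gd^I$, let $H^j_{I,W}$ be the compactly supported cohomology of the geometric generic fiber of the stack of $G$-shtukas of level $N$, with coefficients in the Satake sheaf of $W$ (\cite{Va}, \cite{VL}). The middle degree is $j=0$. For $I=\emptyset$ one gets the compactly supported automorphic forms. The group $\Gamma^I$ acts on $H^j_{I,W}$, and so does the Hecke algebra $\mb T$ of the places of $U$.

In \cite{X1}, Xue defined the cuspidal part of $H^j_{I,W}$ for every $j$. She showed that it is finite-dimensional and consists of the Hecke-finite classes. It remains to say what these spaces are. The conjectures of Arthur \cite{Ar} and Kottwitz \cite{Ko} for Shimura varieties suggest the answer. A discrete Arthur parameter $\psi$ with centralizer $S_\psi$ should contribute $(A_\psi\otimes W)^{S_\psi}$, where $A_\psi$ is a representation of $S_\psi$ independent of $W$, and the Arthur $SL_2$ should give the cohomological grading.

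\medskip

Following an idea of Drinfeld, V.~Lafforgue and Zhu \cite{LZ} proved a formula of this shape at elliptic Langlands parameters, that is, when the $SL_2$ is trivial. Their method treats each degree separately and does not say which degrees occur. For $N=\emptyset$, and under restrictions on the characteristic, one can use the geometric Langlands correspondence together with \cite{AGKRRV}. This is how Gaitsgory, V.~Lafforgue and Raskin \cite{GLR} attach discrete Arthur parameters to unramified cusp forms. For arbitrary $N$, Arthur parameters of cusp forms are constructed in the preprints \cite{OA1}, \cite{OA2}. One step of \cite{OA1} bounds cohomological degrees by $SL_2$-weights up to an unspecified additive constant. For the formula of Arthur and Kottwitz one needs the exact bound, and we prove it here.

\medskip

By a \emph{parameter} we mean a homomorphism $\psi:\Gamma\times SL_2(E)\to\Gd(E)$ which is algebraic on $SL_2$ and is continuous and semisimple on $\Gamma$. No purity condition is imposed on $\psi|_\Gamma$, so that Eisenstein series are accounted for. Let $h_\psi:\mb G_m\to\Gd$ be the restriction of $\psi$ to the diagonal torus, and put
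$$\sigma_\psi(\gamma)=\psi(\gamma)\,h_\psi(q^{\deg(\gamma)/2})\qquad(\gamma\in\Gamma).$$
We call $\psi$ \emph{discrete} if its centralizer $S_\psi$ is finite. Let $W_{\psi,j}\subset W$ be the subspace of weight $j$ for the diagonal action of $h_\psi$. It is a representation of $S_\psi\times\Gamma^I$, where $\Gamma^I$ acts through $\sigma_\psi^I$. Let $a_\psi(W)$ be the largest $j$ with $W_{\psi,j}\ne0$.

Let $\mm$ be the kernel of a character $\mb T\to E$. We call $\mm$ \emph{integral} if this character sends $\Zl$-valued functions into $\overline{\mb Z}_\ell$. All systems of eigenvalues in the cuspidal cohomology are integral, by \cite{X3}. Let $\Psi(\mm)$ be the set of conjugacy classes of parameters $\psi$ such that $\sigma_\psi$ has the Satake parameters of $\mm$. The top of the Eisenstein range is
$$b_\mm(W)=\max\{a_\psi(W)\mid \psi\in\Psi(\mm)\text{ is not discrete}\},$$
with $\max\emptyset=-\infty$. Our main result is the following.

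\begin{thm}\label{thm-main}
Let $\mm$ be integral. For each discrete $\psi\in\Psi(\mm)$ there is a finite-dimensional representation $A_\psi$ of $S_\psi$, independent of $I$, $W$ and $j$, with the following property. There are $\Gamma^I$-equivariant maps, functorial in $W$,
\begin{equation}\label{eq-main}
(H^j_{I,W})_\mm\longrightarrow\bigoplus_{\psi\in\Psi(\mm)\ \mathrm{discrete}}(A_\psi\otimes W_{\psi,j})^{S_\psi},
\end{equation}
which are bijective for $j>b_\mm(W)$ and surjective for $j=b_\mm(W)$. They are $\mb T$-linear, with $\mm$ acting by zero on the right.
\end{thm}

\begin{cor}\label{cor-main}
Let $\mm$ be integral.

(a) If $(H^j_{I,W})_\mm\neq0$, then $j\le a_\psi(W)$ for some $\psi\in\Psi(\mm)$.

(b) For $j>b_\mm(W)$, the space $(H^j_{I,W})_\mm$ is a direct summand of the cuspidal cohomology. It is semisimple under $\Gamma^I$ and pure of weight $j$.

(c) If $\mm$ comes from an elliptic Langlands parameter, then $(H^j_{I,W})_\mm=0$ for all $j\ne0$.
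\end{cor}

For example, let $G=SO_5$ and let $\mm$ come from a Saito--Kurokawa parameter. Then $b_\mm(W)=0$, and the theorem describes the cohomology in all positive degrees. The map (\ref{eq-main}) need not be injective for $j=b_\mm(W)$: take $G=PGL_2$, $I=\emptyset$ and the eigenvalues of the constant function.

The case $I=\emptyset$ shows that $\bigoplus_\psi A_\psi^{S_\psi}$ is a quotient of the space of compactly supported automorphic forms. One expects it to be the $\mm$-part of the discrete spectrum. We do not prove this, nor do we compute $A_\psi$ in terms of local packets.

\medskip

For a dominant coweight $\lambda$, let $\Gr^\lambda$ be the corresponding orbit in the affine grassmannian and $j_\lambda$ its inclusion in its closure $\Gr^{\le\lambda}$. The orbit is an affine bundle over a flag variety $G/P_\lambda$. Put $d_\lambda=\dim\Gr^\lambda$ and $n_\lambda=\dim G/P_\lambda$. Let $Z_N$ be the geometric generic fiber of the stack of shtukas of level $N$ with one paw bounded by $\lambda$. We also write $j_\lambda$ for the inclusion of its open stratum. Theorem \ref{thm-main} rests on the following statement.

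\begin{thm}\label{thm-intro-geo} (Theorem \ref{thm-geo})
We have $H^j_c(Z_N,Rj_{\lambda*}\Fl[d_\lambda])=0$ for $j>n_\lambda$.
\end{thm}

As in the work of Caraiani and Scholze \cite{CS} on Shimura varieties, we apply Artin vanishing along a Hodge--Tate period morphism. For Shimura varieties this requires properness or the minimal compactification, and we have neither. Instead we embed the space of shtukas with infinite level in a Sato grassmannian, and we show that the Pl\"ucker coordinates tend to zero at infinity, as cusp forms do. For Drinfeld modules, this kind of embedding goes back to Drinfeld, Mumford and Anderson (see \cite{An}). We also use the function field version of the Igusa stack, which is studied by Li-Huerta \cite{LH}.

\subsection*{Structure of the paper}

Section 1 contains the estimate for the Pl\"ucker coordinates, and Section 2 the proof of Theorem \ref{thm-intro-geo}. In Section 3 we use the derived Satake equivalence to turn that theorem into a degree bound along each nilpotent orbit. In Section 4 we combine this upper bound with the lower bound given by weights, and prove Theorem \ref{thm-main}.

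\subsection*{Notations and conventions}

\sssec{}
A geometric Frobenius element of $\Fq$ has degree $1$. We fix $q^{1/2}\in E$ and an isomorphism $E\simeq\mb C$, with which weights are measured. The Satake sheaf $\mc S_W$ is perverse relative to the paws and pure of weight $0$. We write $\gd=\on{Lie}\Gd$.

\sssec{}
We fix a place $x$ of $X$. Let $C$ be the completion of an algebraic closure of $F_x$. The tautological point $\xi\in X(C)$ is a geometric generic point, and all fibers are taken at $\xi$. We write $\ta$ for the pullback by $\on{Id}_X\times\on{Frob}_q$.

\sssec{}
For diamonds and their six functors we follow \cite{Sc} and \cite{FS}. We use freely the comparison theorems of \cite{Hu} between algebraic and analytic \'etale cohomology.

\section{Shtukas with infinite level and the Sato grassmannian}

This section provides the charts and the estimate which replace a minimal compactification. Its main result is Proposition \ref{prop-bounded}. We fix $\lambda$ and put $d=d_\lambda$.

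\subsection{Reminder of stacks of shtukas}

\sssec{}
For a $C$-algebra $R$, an $R$-point of $Z_N$ is a $G$-bundle $\mc G$ on $X_R$, a modification $\phi:\mc G\dashrightarrow\ta\mc G$ at $\xi$ bounded by $\lambda$, and a trivialization along $N$ compatible with $\phi$. We recall three facts from \cite[Proposition 2.16]{Va} and \cite[Section 2]{VL}.

(i) $Z_N$ is a Deligne--Mumford stack locally of finite type, which is empty or of dimension $d$. Changes of level are finite \'etale Galois covers.

(ii) A quasi-compact open substack becomes a quasi-projective scheme at sufficiently deep level.

(iii) The morphism $\epsilon$ from $Z_N$ to the quotient of $\Gr^{\le\lambda}$ by a large jet group of $G$ is smooth. In particular $Rj_{\lambda*}$ commutes with $\epsilon^*$.

\sssec{}\label{sss-infty}
Choose $z\in F$ which is a uniformizer at $x$ and vanishes at the points of $N$. We view it as a finite morphism $z:X\to\mb P^1$. Let $\Sigma$ be its set of zeros and $\zeta=z(\xi)$, so that $0<|\zeta|<1$.

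Let $Z_\infty$ be the limit of the $Z_{N'}$ over all levels $N'$ supported on $\Sigma$. By (ii) it is a separated scheme. It classifies the triples $(\mc G,\phi,t)$, where $t$ is a trivialization of $\mc G$ on the formal neighborhood of $\Sigma$ such that $\phi\circ t=\ta t$. The group $G(\mc O_\Sigma)$ acts on it, where $\mc O_\Sigma=\prod_{v\in\Sigma}\mc O_v$.

\sssec{}
Fix an embedding $G\subset SL_r$. Choose $m\geq1$ such that $\phi$ and $\phi^{-1}$ have poles of order at most $m$ on the vector bundle associated with $\mc G$. Let $\mc V$ be the direct image of this bundle by $z$. It is a vector bundle on $\mb P^1_R$ of rank $\nu=r\deg z$, with constant Euler characteristic $\chi$.

Fix a basis of $\mc O_\Sigma^r$ over $\Fq[[z]]$. Put $\mb K_+=\Fq[[z]]^\nu$ and $\mb K=\Fq((z))^\nu$. A \emph{monomial} is the product of a basis vector and a power of $z$. The trivialization $t$ gives embeddings
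$$\mc W=H^0((\mb P^1\smallsetminus0)_R,\mc V)\subset R((z))^\nu,\qquad \mc W_k=H^0(\mb P^1_R,\mc V(k))=\mc W\cap z^{-k}R[[z]]^\nu .$$
Here $\mc V(k)$ allows poles of order $k$ at $0$.

\subsection{Affine charts}

\sssec{}
Call a subspace $T\subset\mb K$ \emph{admissible} if it is the closed span of a set of monomials and if, for some $k_0$,
$$z^{k_0}\mb K_+\subset T\subset z^{-k_0}\mb K_+,\qquad \dim z^{-k_0}\mb K_+/T=\chi+\nu k_0 .$$
The complex $\mc W\to(\mb K/T)\otimes R$ is then perfect of rank $0$. It differs from $R\Gamma(\mc V)$ by constant vector spaces with monomial bases. So its determinant is a section $\theta_T$ of the line bundle $\mc L=\det R\Gamma(\mc V)^{-1}$ on $Z_\infty$.

Let $Z_T\subset Z_\infty$ be the locus where $\theta_T$ is invertible. On $Z_T$ we have
\begin{equation}\label{eq-Wk}
H^1(\mc V(k))=0,\qquad \mc W_k\xrightarrow{\sim}(z^{-k}\mb K_+/T)\otimes R\qquad(k\ge k_0).
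\end{equation}
The $Z_T$ cover $Z_\infty$. Indeed, at a field-valued point choose $k$ with $H^1(\mc V(k))=0$, and then a set of monomial coordinates on which $\mc W_k$ projects bijectively.

\begin{lem}\label{lem-affine}
The scheme $Z_T$ is affine. Its ring of functions is generated by the coefficients of the map $(\mb K/T)\otimes R\xrightarrow{\sim}\mc W\subset R((z))^\nu$.
\end{lem}

\begin{proof}
Let $\mb A$ be the infinite-dimensional affine space of linear sections of the projection $R((z))^\nu\to(\mb K/T)\otimes R$. We show that $Z_T\to\mb A$ is a closed immersion.

An $R$-point of $\mb A$ gives a decomposition $R((z))^\nu=\mc W\oplus(T\widehat\otimes R)$, compatible with base change. A vector lies in $\mc W$ if and only if the coefficients of its second component vanish. Hence the stability of $\mc W$ under $\mc O(X\smallsetminus\Sigma)$ is a closed condition.

Assume that it holds. For $k\ge k_0$, the inclusion and the multiplication by $z^{-1}$ define a map $\mc W_k\otimes\mc O(-1)\to\mc W_{k+1}\otimes\mc O$ on $\mb P^1_R$. It is injective at every point, so its cokernel is a vector bundle $\mc V(k+1)$. The sections of $\mc V$ outside $0$ form $\mc W$, and its completion at $0$ is $R[[z]]^\nu$. Thus $\mc V$ is a $z_*\mc O_X$-module. It comes from a unique vector bundle on $X_R$ trivialized on the formal neighborhood of $\Sigma$. This is the usual Krichever correspondence.

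Embed the affine variety $GL_r/G$ as a closed orbit in a representation. A $G$-structure compatible with $t$ is then an extension to $X_R$ of a given formal section of the associated vector bundle. Similarly, $\phi$ is an extension of the formal section $\ta t\circ t^{-1}$, with a pole of order at most $m$ at $\xi$. Such extensions are unique, and they satisfy all the equations that the formal sections satisfy. Their existence is a closed condition: apply the second paragraph to these vector bundles, locally on $\Spec R$. Finally, the bound by $\lambda$ is a closed condition.
\end{proof}

\sssec{}\label{sss-B}
For a small open subgroup $K\subset G(\mc O_\Sigma)$, the quotient $Z_T/K$ is therefore an affine scheme of finite type. Let $Z_\infty^\an$ be the diamond over $C$ associated with $(R,R^+)\mapsto Z_\infty(R)$. It is locally spatial and partially proper.

For an open affinoid $B\subset(Z_T/K)^\an$, let $B_\infty$ be its inverse image in $Z_T^\an$. It is affinoid perfectoid, being the perfected limit of finite \'etale covers of $B$. A rational subset $A\subset B_\infty$ comes from a rational subset at some finite level. Hence
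\begin{equation}\label{eq-artin}
H^j(A,\Fl)=0\qquad\text{for }j>d.
\end{equation}
This follows by passage to the limit from Artin vanishing for affinoid spaces of dimension at most $d$ over $C$ (\cite{Be}; see also \cite[Theorem 7.3]{BM}).

\subsection{The period morphism}

\begin{lem}\label{lem-converge}
Let $R$ be a perfectoid $C$-algebra and $(\mc G,\phi,t)\in Z_\infty(R)$. Then $t$ extends to a trivialization of $\mc G$ on the locus $|z|<|\zeta|^{1/q}$.
\end{lem}

\begin{proof}
Write $\mc V|_{\mb A^1_R}$ as a direct summand of a free $R[z]$-module. A column $v=\sum v_iz^i$ of $t$ satisfies $\ta v=\Phi v$, for a matrix $\Phi$ whose only pole is at $\zeta$. Use the spectral norm on $R$, and let $\rho<|\zeta|$. There is a constant $c$ such that
$$\|v_k\|^q\rho^k\le c\max_{i\le k}\|v_i\|\rho^i\qquad\text{for all }k.$$
So $y_k=\max_{i\le k}\|v_i\|\rho^{i/q}$ satisfies $y_k^q\le cy_k$, and is bounded. This proves the convergence of $t$. The dual bundle gives that of $t^{-1}$. The $G$-structure is respected because it is respected formally.
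\end{proof}

\sssec{}
In particular $t$ trivializes $\mc G$ near $\xi$. The modification $\phi$ then defines a point of $\Gr^{\le\lambda}$. We get the period morphism
$$\pi:Z_\infty^\an\to\Gr^{\le\lambda},$$
where we use the same symbol for a projective variety and its diamond. It is equivariant for $G(\mc O_\Sigma)$, which acts on $\Gr^{\le\lambda}$ through $G(\mc O_x)\to G(C[[z-\zeta]])$.

\sssec{}
Put $a=(1-\zeta/z)^m$. There is an exact sequence
\begin{equation}\label{eq-Q}
0\to\ta\mc V(k)\xrightarrow{a\phi^{-1}}\mc V(k+m)\to Q\to0,
\end{equation}
in which $Q$ is supported at $\zeta$. Through $t$, it is a quotient of $(R[z]/(z-\zeta)^{2m})^\nu$ which depends only on the period. So $Q$ is the pullback by $\pi$ of a quotient of a trivial bundle on $\Gr^{\le\lambda}$, again written $Q$. Its determinant is the ample determinant line bundle. We give $Q$ and $\det Q$ the quotient norms $\|\cdot\|$.

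Taking determinants of cohomology in (\ref{eq-Q}) for $k=0$, we obtain
\begin{equation}\label{eq-det}
\pi^*\det Q\simeq\mc L^{q-1}.
\end{equation}
Another choice of $k$ changes this isomorphism by a constant.

\subsection{Pl\"ucker coordinates tend to zero at infinity}

\begin{prop}\label{prop-bounded}
Let $T$ be admissible and $\varepsilon>0$. The locus in $Z_T^\an$ where $\|\theta_T^{q-1}\|\ge\varepsilon$ is contained in one of the affinoids $B_\infty$ of \ref{sss-B}.
\end{prop}

\begin{proof}
By Lemma \ref{lem-affine}, it suffices to bound each coefficient function on this locus. We may consider points with values in a spherically complete, algebraically closed extension of $C$. Below, $c$ denotes constants which may depend on $k$, but not on the point.

Fix $\rho$ with $|\zeta|<\rho<|\zeta|^{1/q}$, and put $\|\sum v_iz^i\|_\rho=\max|v_i|\rho^i$. By Lemma \ref{lem-converge}, this is a norm on $\mc W_k$. It induces a norm on $\det\mc W_k$, equal to the maximum of the minors weighted by powers of $\rho$. Determinant norms are multiplicative in short exact sequences with induced and quotient norms.

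For $k\ge k_0$, let $w_k$ be the generator of $\det\mc W_k$ given by (\ref{eq-Wk}) and the monomial basis. Put $u_k=\log\|w_k\|_\rho$. One minor of $w_k$ equals $1$, so $u_k\ge-c$. Each coefficient function is, up to sign, a minor of $w_k$ for all large $k$. So we have to bound $u_k$ from above for large $k$.

(1) The difference $u_k-u_{k-1}$ is the logarithm of the norm of the standard generator of $\det(\mc W_k/\mc W_{k-1})$. Multiplication by $z^{-1}$ is an isomorphism $\mc W_k/\mc W_{k-1}\to\mc W_{k+1}/\mc W_k$ of norm at most $\rho^{-1}$, and it matches the generators. Hence $u_{k+1}-u_k\le u_k-u_{k-1}+c$. Since $u_{k_0}\ge-c$, we get
\begin{equation}\label{eq-concave}
u_{k+m}\le\Big(1+\frac m{k-k_0}\Big)u_k+c\qquad(k>k_0).
\end{equation}

(2) By (\ref{eq-Q}), the sequence $0\to\ta\mc W_k\xrightarrow{a}\mc W_{k+m}\to Q\to0$ is exact. The generator $w_k$ is $\pm\theta_T^{-1}$. So $w_{k+m}=a(\ta w_k)\otimes\theta_T^{q-1}$, up to a constant.

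For $v\in\mc W_{k+m}$, the series $z^{k+m}v$ is holomorphic on the disc $|z|\le\rho$, which contains $\zeta$. Therefore $\mc W_{k+m}\to Q$ has norm at most $c$. For the same reason, for $v\in\ta\mc W_k$ we have
$$\|v\|_{\rho^q}\le c\,\|av\|_{\rho^q}\le c\,\|av\|_\rho .$$
Finally $\|\ta w_k\|_{\rho^q}=\|w_k\|_\rho^q$. These three facts give
\begin{equation}\label{eq-frob}
u_{k+m}\ge q\,u_k+\log\|\theta_T^{q-1}\|-c .
\end{equation}

For $k>k_0+m$ we have $1+m/(k-k_0)<q$. Then (\ref{eq-concave}) and (\ref{eq-frob}) bound $u_k$ from above.
\end{proof}

\section{Vanishing for costandard sheaves}

We now prove the geometric vanishing theorem, in three steps. Its $\ell$-adic form is Corollary \ref{cor-ladic}.

\subsection{Geometric statement}

\begin{thm}\label{thm-geo}
For every $N$ and $\lambda$, we have $H^i_c(Z_N,Rj_{\lambda*}\Fl)=0$ for $i>d_\lambda+n_\lambda$.
\end{thm}

\sssec{}
Write $d=d_\lambda$, $n=n_\lambda$ and $j=j_\lambda$. The compactly supported cohomology of the base of a finite Galois cover is the derived coinvariants of that of the cover. An upper bound on degrees therefore descends. So we may enlarge $N$ and assume that its support is $\Sigma$. Then $Z_N=[Z_\infty/K]$ for a pro-$p$ group $K=K_x\times K^x\subset G(\mc O_\Sigma)$, where $p$ is the characteristic. Put
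$$\mc P=R\pi_!\Fl .$$
This is a $K$-equivariant complex on $\Gr^{\le\lambda}$.

\subsection{Proof of Theorem \ref{thm-geo}: step 1}

\sssec{}
The open Iwahori orbit in $\Gr^{\le\lambda}$ is the inverse image of the big cell of $G/P_\lambda$. It is also the non-vanishing locus of an extremal section of $\det Q$. Now $n+1$ general translates of the big cell cover $G/P_\lambda$. So there are sections $s_0,\dots,s_n$ of $\det Q$ whose non-vanishing loci have union $\Gr^\lambda$. For $c\in|C^\times|$ put
$$\Omega_{i,c}=\{\,|s|\le c\,|s_i|\text{ for every Pl\"ucker coordinate }s\text{ of }Q\,\}.$$
These are quasi-compact open subsets, and $\|s_i\|\ge c^{-1}$ on $\Omega_{i,c}$. As $c$ grows, the unions $\Omega_c=\bigcup_i\Omega_{i,c}$ exhaust the analytic space of $\Gr^\lambda$.

\begin{prop}\label{prop-step1}
We have $H^i(\Omega_c,\mc P)=0$ for $i>d+n+1$.
\end{prop}

\begin{proof}
Let $\Omega$ be an intersection of some of the $\Omega_{i,c}$. By the \v Cech spectral sequence, it suffices to show that $H^i(\Omega,\mc P)=0$ for $i>d+1$.

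Let $s$ be one of the sections $s_i$ used to define $\Omega$, and put $Y=\pi^{-1}(\Omega)$. By (\ref{eq-det}), $f_T=\theta_T^{q-1}/\pi^*s$ is a function on $Y$. For $\varepsilon\in|C^\times|$, the locus $\{|f_T|\ge\varepsilon\}\subset Y$ lies in some $B_\infty$ by Proposition \ref{prop-bounded}. It is a rational subset of $B_\infty$, since $\theta_T^{q-1}$ trivializes $\pi^*\det Q$ there.

For a finite family $f_1,\dots,f_l$ of the functions $f_T$, put
$$V=\bigcup_{k}\{|f_k|\ge\varepsilon\},\qquad Y_k=\{|f_1|\le\varepsilon,\dots,|f_k|\le\varepsilon\}\quad(0\le k\le l).$$
As the family grows and $\varepsilon$ tends to $0$, the quasi-compact open sets $V$ exhaust $Y$. By the definition of $R\pi_!$ (\cite[Section 22]{Sc}) and partial properness, $R\Gamma(\Omega,\mc P)$ is the colimit of the $R\Gamma(Y,j_{V!}\Fl)$. The closed set $Y\smallsetminus Y_l$ lies in $V$, and $V$ lies in the corresponding closed set for any smaller $\varepsilon$. Hence
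$$R\Gamma(\Omega,\mc P)=\varinjlim R\Gamma(Y,Y_l;\Fl).$$

The relative cohomology $R\Gamma(Y,Y_l)$ is a successive extension of the $R\Gamma(Y_{k-1},Y_k)$. Put $A_k=Y_{k-1}\cap\{|f_k|\ge\varepsilon\}$. By excision,
$$R\Gamma(Y_{k-1},Y_k)=R\Gamma(A_k,A_k\cap Y_k).$$
Both $A_k$ and $A_k\cap Y_k$ are rational subsets of some $B_\infty$. By (\ref{eq-artin}), this complex lies in degrees at most $d+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-geo}: step 2}

We must commute $R\pi_!$ with $Rj_*$. This is not formal, because $\pi$ is not proper. We do it by showing that $\mc P$ comes from the stack of bundles on the Fargues--Fontaine curve.

\sssec{}
Let $S=\on{Spa}(R,R^+)$ be affinoid perfectoid over $C$. Then $\tau$ is an automorphism of the adic space $X\times S$. The tube $D$ of $x$ in $X\times S$ is a finite union of open unit discs with coordinate $z$. Let $D^*=D\smallsetminus\{z=0\}$. For $i\in\mb Z$, let $\xi_i\subset D^*$ be the pullback of the divisor $\xi$ by $\tau^i$. On it we have $|z|=|\zeta|^{q^i}$.

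The stack $\Bun_{G,x}$ of \cite{FS} for the local field $F_x$, taken over $C$, classifies the $\tau$-equivariant $G$-bundles on $D^*$. For $y\in\Gr(S)$, let $\mc E_y$ be the modification of the trivial bundle on $D^*$ by ${}^{\tau^i}y$ at $\xi_i$, for all $i\in\mb Z$. This defines the Beauville--Laszlo morphism $\Gr\to\Bun_{G,x}$.

Let $\on{Igs}$ be the v-stack of $\tau$-equivariant $G$-bundles on $(X\smallsetminus x)\times S$ with an invariant formal trivialization along $\Sigma\smallsetminus x$. Restriction to $D^*$ maps it to $\Bun_{G,x}$. The next lemma is the analogue of Scholze's fiber product description of Shimura varieties; compare \cite[Section 4]{LH}.

\begin{lem}\label{lem-igusa}
There is a $K$-equivariant isomorphism $Z_\infty^\an\simeq\on{Igs}\times_{\Bun_{G,x}}\Gr^{\le\lambda}$ under which $\pi$ is the second projection.
\end{lem}

\begin{proof}
We use GAGA: locally on $S$, analytification is an equivalence between vector bundles on $X_R$ and on $X\times S$ (see \cite{LH}). Here it can be seen as follows. By $z_*$ we reduce to $\mb P^1$. Near a point of $S$, Birkhoff factorization over the completed residue field makes the transition matrix a small perturbation of a diagonal matrix of powers of $z$. So a twist of the bundle is generated by finitely many global sections. Doing this twice presents the bundle as the cokernel of a map between sums of the $\mc O(i)$, and such maps are algebraic. The case of $G$-bundles follows by the Tannakian formalism.

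For $y\in\Gr^{\le\lambda}(S)$, let $\mc E_y^+$ be the modification of the trivial bundle on $D$ by ${}^{\tau^i}y$ at $\xi_i$, for $i<0$ only. The identity defines a modification $\mc E_y^+\dashrightarrow\ta\mc E_y^+$ at $\xi$.

Let $(\mc G,\phi,t)$ have period $y$. By Lemma \ref{lem-converge}, $t$ is an isomorphism $\mc E_y^+\simeq\mc G$ on the part $|z|<|\zeta|^{1/q}$ of $D$. By the definition of $y$, the map $\ta t=\phi\circ t$ is an isomorphism $\ta\mc E_y^+\simeq\ta\mc G$ on the same locus. So $t$ is an isomorphism on $|z|<|\zeta|^{1/q^2}$, and by induction on all of $D$. Thus $\pi^{-1}(y)$ classifies the pairs $(\mc G,\phi)$ with an invariant formal trivialization along $\Sigma\smallsetminus x$ and an isomorphism $\mc G|_D\simeq\mc E_y^+$ compatible with $\phi$.

Given such a datum, modify $\mc G|_{(X\smallsetminus x)\times S}$ by ${}^{\tau^i}y$ at $\xi_i$ for all $i\ge0$. Then $\phi$ becomes an isomorphism. We obtain a point of $\on{Igs}$ whose restriction to $D^*$ is identified with $\mc E_y$. The inverse operation undoes these modifications, glues in $\mc E_y^+$, and applies GAGA.
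\end{proof}

\begin{prop}\label{prop-step2}
We have $R\Gamma_c(Z_N,Rj_*\Fl)\simeq R\Gamma([\Gr^\lambda/K],\mc P)$.
\end{prop}

\begin{proof}
Consider the morphisms
$$\beta:[\Gr^{\le\lambda}/K]\to\mf B=\Bun_{G,x}\times[*/K^x],\qquad \bar\pi:[\on{Igs}/K^x]\to\mf B .$$
The Beauville--Laszlo morphism is surjective for the pro-\'etale topology (\cite[Proposition III.3.1]{FS}). By Lemma \ref{lem-igusa} for all $\lambda$ and \cite[Proposition 13.4]{Sc}, the morphism $\bar\pi$ is representable in locally spatial diamonds. It is also partially proper and locally of finite transcendence dimension. So $\overline{\mc P}=R\bar\pi_!\Fl$ is defined, and $\mc P=\beta^*\overline{\mc P}$ by base change.

The trivial bundle defines an open substack $[*/G(F_x)]$ of $\Bun_{G,x}$ (\cite[Theorem III.2.4]{FS}). Hence $[\Gr^{\le\lambda}/K_x]$ is \'etale over the Hecke stack of modifications $\mc E'\dashrightarrow\mc E$ bounded by $\lambda$. The projection of this Hecke stack to $\mc E$ is, locally on the base, a product with a Schubert variety. It follows that $\beta j$ is cohomologically smooth of dimension $d$. It also follows that $\mc A=j_!\Fl(d)[2d]$ is universally locally acyclic for $\beta$ (\cite[Proposition VI.6.5]{FS}).

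For such a complex, the relative Verdier dual $\mb D\mc A$ commutes with base change, and
$$\mb D\mc A\otimes\beta^*\overline{\mc P}\simeq R\mc Hom(\mc A,R\beta^!\overline{\mc P})$$
(\cite[IV.2.15, IV.2.19, IV.2.23]{FS}). Here $\mb D\mc A=Rj_*\Fl$. So this isomorphism reads
$$Rj_*\Fl\otimes\mc P\simeq Rj_*j^*\mc P\qquad\text{on }[\Gr^{\le\lambda}/K].$$
By the compatibility with base change, $Rj_*\Fl$ comes from the algebraic complex of the same name on the local Hecke stack. Its pullback by $\pi$ is thus the analytification of the complex $Rj_*\Fl$ on $Z_N$.

Now $\Gr^{\le\lambda}$ is proper and $K$ is a pro-$p$ group. The projection formula and the comparison theorem identify the cohomology of the left side with $R\Gamma_c(Z_N,Rj_*\Fl)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-geo}: step 3}

\sssec{}
The complex $R\Gamma([\Gr^\lambda/K],\mc P)$ is the derived limit of the $R\Gamma(\Omega,\mc P)^K$, where $\Omega$ runs through an exhausting sequence of $K$-stable quasi-compact open subsets of $\Gr^\lambda$. This sequence and the family $(\Omega_c)$ are cofinal in each other. By Proposition \ref{prop-step1}, the pro-system $H^i(\Omega,\mc P)$ is zero for $i>d+n+1$. By Proposition \ref{prop-step2},
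\begin{equation}\label{eq-weak}
H_c^i(Z_N,Rj_*\Fl)=0\qquad\text{for }i>d+n+2 .
\end{equation}

\sssec{}
The error term $2$ does not depend on the group, so we can remove it by taking powers. Suppose that $H^i_c(Z_N,Rj_*\Fl)\ne0$. The stack attached to $G^l$ and $(\lambda,\dots,\lambda)$ is $Z_N^l$. By the K\"unneth formula and (\ref{eq-weak}) for $G^l$, we have $li\le l(d+n)+2$. Taking $l=3$ gives $i\le d+n$. This proves Theorem \ref{thm-geo}. \qed

\subsection{Statement with $\ell$-adic coefficients}

\sssec{}
Let $\on{Sph}$ be the stable category of bounded constructible $E$-complexes on $\Gr$ which are equivariant under the positive loop group and have finite-dimensional support. For $\mc K\in\on{Sph}$ put
$$\mc F(\mc K)=R\Gamma_c(Z_N,\epsilon^*\mc K).$$
Here the bound is taken large enough to contain the support, and $R\Gamma_c$ is the colimit over quasi-compact open substacks. The algebra $\mb T$ acts on the functor $\mc F$. Put $\nabla_\lambda=Rj_{\lambda*}E[d_\lambda]$ and $\Delta_\lambda=j_{\lambda!}E[d_\lambda]$.

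\begin{cor}\label{cor-ladic}
If $\mm$ is integral, then $H^i(\mc F(\nabla_\lambda))_\mm=0$ for $i>n_\lambda$.
\end{cor}

\begin{proof}
The cohomology at one level is a direct summand of that at a deeper level, so we may assume $N\ne\emptyset$. Let $\mc H$ be the spherical Hecke algebra over $\Zl$ at a place of $U$. It is noetherian. By \cite{X3}, the cohomology groups with coefficients in Satake sheaves over $\Zl$ are finitely generated $\mc H$-modules. By d\'evissage, so is $M=H^i_c(Z_N,Rj_{\lambda*}\Zl[d_\lambda])$.

For $i>n_\lambda$, Theorem \ref{thm-geo} gives $M=\ell M$. So $M$ is killed by an element of $1+\ell\mc H$. Such an element does not lie in $\mm$.
\end{proof}

\section{Degree bounds along nilpotent orbits}

Here we translate Corollary \ref{cor-ladic} to the dual side. The result is Proposition \ref{prop-orbit}. The idea of testing against costandard sheaves, and of correcting the degrees of fibers by $\mf{sl}_2$-triples, is taken from \cite{OA1}. Propositions \ref{prop-fiber} and \ref{prop-dimG} make the resulting bounds exact. From now on $\mm$ is integral.

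\subsection{Reminder of the derived Satake equivalence}

\sssec{}\label{sss-satake}
Let $\mathsf S$ be the algebra of functions on $\gd$, with the linear forms in degree $2$ and zero differential. Let $\mc D$ be the derived category of $\Gd$-equivariant dg $\mathsf S$-modules. Let $\mc B$ be the flag variety of $\Gd$ and $\widetilde{\mc N}\to\gd$ the Springer map. We use the following results.

(i) (\cite[Theorem 5]{BF}; for the dg form see \cite[Theorem 6.6.1]{BZSV}.) There is a monoidal equivalence $\on{Ind}(\on{Sph})\simeq\mc D$ which sends $\mc S_V$ to $V\otimes\mathsf S$.

(ii) (\cite[Theorem 8.5.2]{ABG}.) Let $\nabla'_\lambda\in\on{Sph}$ be the direct image of $E[d_\lambda]$ from a point of $\Gr^\lambda$ to the local Hecke stack. Equivalently, it is the $*$-averaging of the Wakimoto sheaf of $\lambda$, from the non-equivariant category. Its cohomology is the graded $\mathsf S$-module $H^0(\widetilde{\mc N},\mc O(\lambda))$. Here $\mc O(\lambda)$ is globally generated on $\mc B$, and $H^0(\mc B,\mc O(\lambda))$ is placed in degree $0$.

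(iii) (\cite{Br}.) For dominant $\lambda$ we have $H^{>0}(\widetilde{\mc N},\mc O(\lambda))=0$.

Statements (i) and (ii) are proved over $\mb C$. They pass to our ground field by the usual specialization argument, which is written out in \cite[Section 2]{OA1}.

\sssec{}\label{sss-M}
The category $\mc D$ is rigid. So every $E$-linear exact functor $\mc D\to D(E)$ which commutes with colimits has the form $\mc K\mapsto(\mc K\otimes_{\mathsf S}\mc K')^{\Gd}$ for a unique $\mc K'\in\mc D$. Let $\mc M\in\mc D$ be the object which corresponds to $\mc F$, extended to $\mc D$ by colimits.

The algebra $\mb T$ acts on $\mc M$ in the homotopy category. Every construction below is functorial in $\mc M$. Hence $\mb T$ acts on all the cohomology groups and spectral sequences that occur, and we can localize them at $\mm$.

\sssec{}
Let $e\in\gd$ be nilpotent. Choose an $\mf{sl}_2$-triple $(e,h,f)$, and write $h$ also for the cocharacter. In an object of $\mc D$, define the \emph{$h$-degree} of an element as its cohomological degree plus its weight under $h$. Signs are still governed by the cohomological degree.

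Evaluation at $e$ is a homomorphism $\mathsf S\to E$ which preserves the $h$-degree. Denote the resulting module by $E_e$, and put
$$\omega_e(\mc K)=\mc K\otimes^L_{\mathsf S}E_e,$$
graded by the $h$-degree. The functor $\omega_e:\mc D\to D(E)$ commutes with colimits. On cohomology it takes tensor products to tensor products.

\subsection{Fibers of costandard sheaves}

\begin{prop}\label{prop-fiber}
The complex $\omega_e(\nabla_\lambda)$ lies in degrees at most $n_\lambda$.
\end{prop}

\begin{proof}
(1) We first find a bound independent of $\lambda$. Let $L_\lambda$ be the Levi quotient of $P_\lambda$. Then $\nabla'_\lambda$ is a successive extension of the $\nabla_\lambda\otimes H^i(L_\lambda)[-i]$. So the top degree of $\omega_e(\nabla'_\lambda)$ exceeds that of $\omega_e(\nabla_\lambda)$ by $\dim L_\lambda$, and it suffices to bound the former.

The sheaves $\mc T_p=\mc Tor_p^{\mathsf S}(\mc O_{\widetilde{\mc N}},E_e)$ are finitely many $\mb G_m$-equivariant coherent sheaves on the Springer fiber $\mc B_e\subset\mc B$. By (ii) and (iii) of \ref{sss-satake}, it suffices to bound from above the $h$-degrees in
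$$\bigoplus_{\lambda\ \mathrm{dominant}}H^i(\mc B,\mc T_p\otimes\mc O(\lambda)).$$
Since the $\mc O(\lambda)$ are globally generated, this is a finitely generated module over the finitely generated algebra $\bigoplus_\lambda H^0(\mc B,\mc O(\lambda))$.

A point of $\mc B_e$ defines a line in $H^0(\mc B,\mc O(\lambda))^*$ which is killed by $e$. This line lies in the sum of the weight spaces of weight $\ge0$ for $h$. So a section of positive weight vanishes at every point of $\mc B_e$, and acts nilpotently on our module. The other homogeneous generators of the algebra do not raise the $h$-degree. This gives the bound.

(2) Let $\mc C\subset\on{Sph}$ be the class of successive extensions of the $\nabla_\lambda[i]$ with $i\ge n_\lambda$. We claim that $\mc C$ is stable under convolution. Let $\mc C'$ be the class of Iwahori-equivariant complexes on $\Gr$ whose costalk at each point $y$ lies in degrees at most the dimension of the Iwahori orbit of $y$. These are the successive extensions of the shifts $\nabla_w[i]$, $i\ge0$, of the costandard perverse sheaves of the Iwahori orbits. The smallest such orbit in $\Gr^\lambda$ has dimension $d_\lambda-n_\lambda$. So an object of $\on{Sph}$ lies in $\mc C$ if and only if it lies in $\mc C'$.

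It is standard (compare \cite{AB}) that convolution with the costandard sheaf of a simple reflection preserves $\mc C'$. Indeed, the dual assertion concerns lower bounds on stalks. The stalk of the dual convolution at $y$ is $R\Gamma_c(\mb A^1,-)[1]$, taken along an affine line. Let $l$ be the dimension of the orbit of $y$. There are three cases. The line lies in that orbit; or it lies in an orbit of dimension $l+1$; or it consists of a $\mb G_m$ in that orbit and a point in an orbit of dimension $l-1$. In each case the result lies in degrees $\ge-l$.

Hence convolution with any costandard sheaf of the affine flag variety preserves $\mc C'$. Filtering the first factor of a spherical convolution by the $\nabla_w[i]$ proves the claim.

(3) By (1), there is a constant $c$ such that $\omega_e(\mc K)$ lies in degrees at most $c$ for all $\mc K\in\mc C$. Apply this to the convolution powers of $\nabla_\lambda[n_\lambda]$. We find that the top degree of $\omega_e(\nabla_\lambda[n_\lambda])$ is at most $0$.
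\end{proof}

\subsection{Cohomological statements}

\begin{prop}\label{prop-dimG}
We have $H^i(\omega_e(\mc M))_\mm=0$ for $i>\dim G$.
\end{prop}

\begin{proof}
Let $\mc K_e\in\mc D$ correspond to the functor $\omega_e$ as in \ref{sss-M}. Then $\omega_e(\mc M)=\mc F(\mc K_e)$. View $\mc K_e$ in $\on{Ind}(\on{Sph})$. It is a filtered colimit of successive extensions of the objects $Rj_{\lambda*}j_\lambda^!\mc K_e$.

The category attached to the stratum $\Gr^\lambda$ is that of modules over $\mathsf R_\lambda=R\Gamma(BL_\lambda,E)$. The object $j_\lambda^!\mc K_e$ corresponds to the module $R\Hom(\Delta_\lambda,\mc K_e)$. The monoidal dual of $\Delta_\lambda$ is $\nabla_{\lambda^*}$, where $\lambda^*=-w_0\lambda$. So this module is $\omega_e(\nabla_{\lambda^*})$, and
$$\mc F(Rj_{\lambda*}j_\lambda^!\mc K_e)=\mc F(\nabla_\lambda)\otimes^L_{\mathsf R_\lambda}\omega_e(\nabla_{\lambda^*}).$$
After localization at $\mm$, both factors have cohomology in degrees at most $n_\lambda$, by Corollary \ref{cor-ladic} and Proposition \ref{prop-fiber}. The cohomology of $\mathsf R_\lambda$ is a polynomial ring on generators of degrees $2\delta_i$, with $\sum(2\delta_i-1)=\dim L_\lambda$. By the Koszul resolution, the tensor product lies in degrees at most $2n_\lambda+\dim L_\lambda=\dim G$.
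\end{proof}

\sssec{}
Let $O$ be the orbit of $e$. It is closed in the open set $\gd^\circ=\gd\smallsetminus(\overline O\smallsetminus O)$. Let $\mc M_O=R\Gamma_O(\gd^\circ,\mc M)\in\mc D$ be the local cohomology. For a representation $W$ of $\Gd$, let $a_O(W)$ be the largest weight of $h$ on $W$. Let $\mf s=e+\ker(\on{ad}f)$ be the Slodowy slice.

\begin{prop}\label{prop-orbit}
(a) The restriction of $H^*(\mc M_O)_\mm$ to $\mf s$ lies in $h$-degrees at most $0$.

(b) We have $H^j((\mc M_O\otimes W)^{\Gd})_\mm=0$ for $j>a_O(W)$.

(c) If $H^*(\omega_e(\mc M))_\mm=0$, then $H^*(\mc M_O)_\mm=0$.
\end{prop}

\begin{proof}
All cohomology groups in this proof are localized at $\mm$. Write $\gd=\bigoplus_i\on{Sym}^{m_i}$ as a representation of $\mf{sl}_2$. The slice has coordinates $x_i$, centered at $e$, of $h$-degrees $m_i+2$.

The action map $\Gd\times\mf s\to\gd$ is smooth, so restriction to $\mf s$ has no higher Tor on equivariant sheaves. Thus $\mc M_O\otimes^L_{\mathsf S}\mc O(\mf s)$ has cohomology $H^*(\mc M_O)|_{\mf s}$. The $x_i$ act locally nilpotently on this cohomology. The Koszul complex for the $x_i$ is $\omega_e(\mc M_O)=\omega_e(\mc M)$.

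Suppose that there is a non-zero class of $h$-degree $p$. Multiplying by a power of $x_1$, we get a non-zero class of $h$-degree $\ge p$ which is killed by $x_1$. It gives a non-zero class of $h$-degree $\ge p+m_1+1$ in the cone of $x_1$. Repeating this with the other coordinates, we get a non-zero class in $\omega_e(\mc M)$ of degree at least $p+\sum(m_i+1)=p+\dim G$. With Proposition \ref{prop-dimG}, this proves (a). Under the hypothesis of (c), it shows that $H^*(\mc M_O)$ vanishes on $\mf s$, hence on $\gd^\circ$.

Now use the spectral sequence
$$H^i(\gd^\circ,H^p(\mc M_O))\Rightarrow H^{i+p}(\mc M_O).$$
It gives (c). For (b), filter the sheaf $H^*(\mc M_O)|_{\gd^\circ}$ by the kernels of the powers of the ideal of $O$. A graded piece is an equivariant sheaf on $O$, and by (a) its fiber $\mathbf F$ at $e$ lies in $h$-degrees at most $0$. After tensoring with $W$ and taking invariants, it contributes the group cohomology $H^i(Z_\Gd(e),\mathbf F\otimes W)$. The index $p$ is the total $h$-degree, where $W$ is graded by $h$.

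This group is a subquotient of $\Lambda^i\mf u^*\otimes\mathbf F\otimes W$, where $\mf u$ is the Lie algebra of the unipotent radical of $Z_\Gd(e)$. The weights of $h$ on $\mf u^*$ are at most $-1$. Hence $p\le-i+a_O(W)$.
\end{proof}

\section{The Arthur--Kottwitz formula}

It remains to bring in the action of the Weil group. We show that discrete parameters are isolated reduced points in the support of the cohomology, and we then prove Theorem \ref{thm-main}.

\subsection{The cohomology as a sheaf on a space of parameters}

\sssec{}\label{sss-xue}
We recall the following from \cite{VL}, \cite{X2} and \cite{X4}.

(i) The cohomology sheaves are ind-smooth on $U^I$. Their fibers $H^j_{I,W}$ carry an action of $\Gamma^I$ compatible with fusion. As a vector space, $H^j_{I,W}$ depends only on the restriction of $W$ to the diagonal $\Gd$, and we write it $H^j_W$.

(ii) For any place $u$ of $U$, the space $H^j_W$ is finitely generated over the spherical Hecke algebra $\mb T_u$.

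(iii) The Hecke operator of a representation $V$ at $u$ is the excursion operator given by the trace of $\on{Frob}_u$ on $V$.

\sssec{}
Put $\bH=H^*(\mc M)$, so that $H^j_W=(\bH^j\otimes W)^\Gd$. For $\gamma\in\Gamma$ and $V\in\on{Rep}(\Gd)$, let $b_V(\gamma)$ be the equivariant endomorphism of $\bH\otimes V$ which induces $(\gamma,1)$ on
$$(\bH\otimes V\otimes W)^\Gd=H^*_{\{1,2\},V\boxtimes W}\qquad\text{for all }W.$$
By fusion, the matrix entries of the $b_V(\gamma)$ commute and satisfy the relations of a homomorphism $b:\Gamma\to\Gd$. This makes $\bH$ an equivariant module over $\mc O(\Hom(\Gamma,\Gd))$, where $\Gamma$ is viewed as an abstract group. The group $\Gamma^I$ acts on $(\bH\otimes W)^\Gd$ through $b^I$. This is Drinfeld's construction (see \cite{LZ}). By (iii), $\mb T$ acts through invariant functions.

Let $\mc X$ be the affine scheme of pairs $(b,e)\in\Hom(\Gamma,\Gd)\times\gd$ such that
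\begin{equation}\label{eq-rel}
\on{Ad}(b(\gamma))\,e=q^{\deg\gamma}\,e\qquad(\gamma\in\Gamma).
\end{equation}
At each of its points $e$ is nilpotent. A parameter $\psi$ defines a point $(\sigma_\psi,e_\psi)$ of $\mc X$, where $e_\psi$ is the image of the standard nilpotent of $\mf{sl}_2$. Versions of the next two lemmas are in \cite[Section 2]{OA2}.

\begin{lem}
The actions of $\mc O(\Hom(\Gamma,\Gd))$ and of $\mathsf S$ make $\bH$ a graded $\Gd$-equivariant $\mc O(\mc X)$-module.
\end{lem}

\begin{proof}
The first Chern class of the determinant line bundle of a modification gives maps $c_V:\mc S_V\to\mc S_V[2](1)$. They are natural in $V$, and $c_{V\otimes W}=c_V\otimes1+1\otimes c_W$. By (i) of \ref{sss-satake}, they come from an element of $(\gd\otimes\gd^*)^\Gd$. Since the line bundle is ample, this element is a non-zero multiple of the tautological one on each simple factor. So it suffices to check the relations with $c_V$ in place of $e$.

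On the stack of iterated shtukas with two paws, let $\mc L_1$ be the determinant line bundle of the modification at the first paw. Cup product with $c_1(\mc L_1)$ is a morphism of cohomology sheaves on $U^2$. On the diagonal it is induced by $c_V\otimes1$. The first partial Frobenius morphism pulls $\mc L_1$ back to $\mc L_1^q$, and the second pulls it back to $\mc L_1$. So this operator commutes with $1\times\Gamma$, and conjugation by $(\gamma,1)$ multiplies it by $q^{\deg\gamma}$. The second fact is (\ref{eq-rel}). The first, applied with one more paw, says that the two actions commute.
\end{proof}

\sssec{}
Let $\mathbf V\subset\bH$ be a finite-dimensional graded $\Gd$-stable subspace. Let $R$ be the quotient of $\mc O(\mc X)$ by the annihilator of $\mathbf V$. Then $\bH$ is the filtered union of the submodules $R\mathbf V$.

\begin{lem}\label{lem-R}
The algebra $R$ is of finite type over $E$. The image in $R$ of $\mc O(\Hom(\Gamma,\Gd))^\Gd$ is finite over $\mb T_u$. At any point of $\Spec R$ with values in a finite $E$-algebra, the homomorphism $b$ is continuous.
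\end{lem}

\begin{proof}
We have $R\subset\Hom_E(\mathbf V,\bH)$. By (ii) of \ref{sss-xue}, each isotypic component of the right side is finitely generated over the noetherian ring $\mb T_u$. This gives the second assertion.

For fixed $\varphi\in\mc O(\Gd)$, the elements $\varphi(b(\gamma))$ lie in finitely many isotypic components. So they span a finitely generated $\mb T_u$-module. Letting $\varphi$ run through generators of $\mc O(\Gd)$, we get the first assertion.

By ind-smoothness, on the geometric fundamental group the map $\gamma\mapsto\varphi(b(\gamma))$ takes values in a finite-dimensional subspace of $R$ and is continuous. This gives the third assertion.
\end{proof}

\begin{lem}\label{lem-attached}
Let $y$ be a point of $\Spec R_\mm$ which lies over a nilpotent orbit $O$. Then the closure of the $\Gd\times\mb G_m$-orbit of $y$ in $\Spec R$ contains $(\sigma_\psi,e_\psi)$ for some $\psi\in\Psi(\mm)$ with $e_\psi\in O$. Here $\mb G_m$ acts by scaling $e$.
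\end{lem}

\begin{proof}
After extending the residue field and conjugating, we may write $y=(b,e)$ with $e\in O(E)$. Let $L$ be the centralizer of a triple $(e,h,f)$. By (\ref{eq-rel}),
$$b(\gamma)=b'(\gamma)\,h(q^{\deg(\gamma)/2})\qquad\text{with } b'(\gamma)\in Z_\Gd(e).$$
Conjugate by $h(t)$, rescale $e$ by $t^{-2}$, and let $t$ tend to $0$. In the limit $b'$ is a homomorphism to $L$, and the image in $\Spec\mb T$ has not changed.

Let $Y$ be the part of the orbit closure which lies over $e$ and on which $b'$ takes values in $L$. It is a closed $L$-stable subscheme of $\Hom(\Gamma,L)$, of finite type. Its image in $\Spec\mb T$ contains a prime contained in $\mm$.

Vinberg's theorem \cite{Vi} says that $H^l/\!/H\to\Gd^l/\!/\Gd$ is finite for every reductive subgroup $H\subset\Gd$. Apply it to $H=L\cdot h(\mb G_m)$. Together with Lemma \ref{lem-R}, it shows that $\mc O(Y)^L$ is integral over $\mb T$. By going up, $Y$ contains a closed $L$-orbit over $\mm$. A point of this orbit is a semisimple homomorphism $\Gamma\to L(E)$, and it is continuous by Lemma \ref{lem-R}. Together with the triple it defines $\psi$.
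\end{proof}

\subsection{Discrete parameters}

\sssec{}
For a parameter $\psi$ put $\|h_\psi\|^2=\on{tr}((\on{ad}h_\psi)^2)$. Let $\Gamma$ act on $\gd$ through $\sigma_\psi$. We have an exact sequence of semisimple representations of $\Gamma$:
\begin{equation}\label{eq-ade}
0\to\mf k\to\gd\xrightarrow{\on{ad}e_\psi}\gd(1)\to\mf c\to0 .
\end{equation}
Suppose that $\psi|_\Gamma$ is pure of weight $0$ on $\gd$. Then $\mf k$ has weights $\ge0$ and $\mf c$ has weights $\le-2$. Moreover $\mf k^\Gamma=\on{Lie}S_\psi$. So
\begin{equation}\label{eq-dimS}
\dim S_\psi=\dim\gd^\Gamma-\dim\gd(1)^\Gamma .
\end{equation}

\begin{lem}\label{lem-discrete}
Let $\psi\in\Psi(\mm)$ be discrete, and let $O$ be the orbit of $e_\psi$.

(a) In every representation of $\Gd$, the homomorphism $\psi|_\Gamma$ is pure of weight $0$.

(b) If $\psi'\in\Psi(\mm)$ is not discrete, then $\|h_{\psi'}\|<\|h_\psi\|$, and $O$ does not meet the closure of the orbit of $e_{\psi'}$. If $\psi'$ is discrete, then $e_{\psi'}\in O$.

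(c) The $\Gd$-orbit $\mc X_\psi$ of $(\sigma_\psi,e_\psi)$ is isomorphic to $\Gd/S_\psi$, is stable under $\mb G_m$, and determines $\psi$. If it meets $\Spec R$, then it is an open subscheme of $\Spec R$.
\end{lem}

\begin{proof}
(a) The Zariski closure of $\psi(\Gamma)$ is reductive, and its center lies in $S_\psi$. So all its characters have finite order. Each irreducible constituent thus has determinant of finite order, and it is pure of weight $0$ by \cite[Th\'eor\`eme VII.6]{LL}.

(b) Let $u$ be a place of $U$. Let $\eta$ be the endomorphism of $\gd$ which records the weights of $\psi'(\on{Frob}_u)$. It commutes with $\psi'(SL_2)$, so $\on{tr}(\eta\circ\on{ad}h_{\psi'})=0$. We compute in two ways the sum of the squares of the weights of the Satake parameter at $u$, and find
$$\|h_\psi\|^2=\|h_{\psi'}\|^2+\on{tr}(\eta^2).$$
If $\|h_{\psi'}\|=\|h_\psi\|$, then $\psi'|_\Gamma$ is pure of weight $0$ on $\gd$. The right side of (\ref{eq-dimS}) depends only on $\mm$, by Chebotarev's theorem. So $\psi'$ is then discrete. This proves the inequality.

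Next, $\|h\|^2$ is the sum of $l(l^2-1)/3$ over the sizes $l$ of the Jordan blocks of $\on{ad}e$. By convexity it does not increase when $e$ degenerates. This gives the assertion on closures.

If $\psi'$ is discrete, then by (a) both $h_\psi$ and $h_{\psi'}$ record the weights of the Satake parameter at $u$. So they are conjugate, and so are $e_\psi$ and $e_{\psi'}$.

(c) By (a), $\sigma_\psi$ determines $h_\psi$. So $(\sigma_\psi,e_\psi)$ determines $\psi$, and its stabilizer is $S_\psi$. Scaling $e_\psi$ amounts to conjugating by $h_\psi$.

For the last assertion, it suffices to show that every tangent vector to $\Spec R$ at $(\sigma_\psi,e_\psi)$ is tangent to the orbit. By Lemma \ref{lem-R}, such a vector is a pair $(c,v)$, where $c:\Gamma\to\gd$ is a continuous cocycle, $v\in\gd(1)$, and $[e_\psi,c(\gamma)]=\gamma v-v$. The image of $v$ in $\mf c$ is invariant, hence zero. After subtracting a vector tangent to the orbit, we may assume $v=0$. Then $c$ takes values in $\mf k$.

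It remains to see that $H^1(\Gamma,\mf k)=0$. This group is an extension of a subspace of $H^1(U_{\overline{\mb F}_q},\mf k)^{\on{Frob}}$ by the Frobenius coinvariants of $H^0(U_{\overline{\mb F}_q},\mf k)$. The first vanishes because $H^1$ has weights $\ge1$ (\cite{De}). The second vanishes because $\mf k^\Gamma=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

\sssec{}
For discrete $\psi\in\Psi(\mm)$, define $A_\psi$ to be the fiber of the $\mc O(\mc X)$-module $\bH$ at $(\sigma_\psi,e_\psi)$. It is a representation of $S_\psi$. It is graded by the $h_\psi$-degree, and we write $A_\psi=\bigoplus_iA_\psi^i$. Restriction to the fiber gives maps
\begin{equation}\label{eq-fiber}
H^j_{I,W}=(\bH^j\otimes W)^\Gd\longrightarrow\bigoplus_i(A_\psi^i\otimes W_{\psi,j-i})^{S_\psi}.
\end{equation}
They are $\Gamma^I$-equivariant, and $\mm$ kills the target.

Let $Y\subset\gd$ be the union of the closures of the orbits of the $e_{\psi'}$, for $\psi'\in\Psi(\mm)$ not discrete. We study the triangle
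\begin{equation}\label{eq-triangle}
R\Gamma_Y(\mc M)\to\mc M\to R\Gamma(\gd\smallsetminus Y,\mc M).
\end{equation}

\begin{lem}\label{lem-closed}
We have $H^j((R\Gamma_Y(\mc M)\otimes W)^\Gd)_\mm=0$ for $j>b_\mm(W)$.
\end{lem}

\begin{proof}
The object $R\Gamma_Y(\mc M)$ is a successive extension of the $\mc M_O$ for $O\subset Y$. Suppose first that $O$ is the orbit of $e_{\psi'}$ for some $\psi'\in\Psi(\mm)$. Then $\psi'$ is not discrete, by Lemma \ref{lem-discrete} (b). So $a_O(W)\le b_\mm(W)$, and Proposition \ref{prop-orbit} (b) applies.

Otherwise, let $e\in O$. By Lemma \ref{lem-attached}, $R_\mm\otimes_{\mathsf S}E_e=0$ for every $\mathbf V$. Hence $\on{Tor}^{\mathsf S}_*(\bH,E_e)_\mm=0$, and $H^*(\omega_e(\mc M))_\mm=0$. Then $O$ contributes nothing, by Proposition \ref{prop-orbit} (c).
\end{proof}

\begin{lem}\label{lem-open}
Restriction to the fibers gives an isomorphism
$$H^j\big((R\Gamma(\gd\smallsetminus Y,\mc M)\otimes W)^\Gd\big)_\mm\simeq\bigoplus_{\psi\ \mathrm{discrete}}\ \bigoplus_i\,(A_\psi^i\otimes W_{\psi,j-i})^{S_\psi}.$$
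\end{lem}

\begin{proof}
Let $y\in\Spec R_\mm$ lie over $\gd\smallsetminus Y$. The parameter $\psi$ given by Lemma \ref{lem-attached} is discrete, by the definition of $Y$. The set $\mc X_\psi$ is open and stable under $\Gd\times\mb G_m$, and it meets the closure of the orbit of $y$. So it contains $y$.

Therefore the part of the scheme $\Spec R_\mm$ over $\gd\smallsetminus Y$ is a finite disjoint union of orbits $\mc X_\psi=\Gd/S_\psi$. It is affine. So $(R\mathbf V)_\mm$ has no higher cohomology on $\gd\smallsetminus Y$. Its sections are the sum of the representations induced from its fibers. Passing to the limit over $\mathbf V$, we get
$$H^*(R\Gamma(\gd\smallsetminus Y,\mc M))_\mm=\bigoplus_\psi\on{Ind}_{S_\psi}^{\Gd}A_\psi .$$
We conclude by Frobenius reciprocity.
\end{proof}

\begin{lem}\label{lem-degree}
We have $A^i_\psi=0$ for $i\ne0$.
\end{lem}

\begin{proof}
Let $O$ be the orbit of $e_\psi$. By the previous proof and Lemma \ref{lem-discrete} (b), the restriction of $\bH_\mm$ to $\gd\smallsetminus Y$ is supported on $O$. So $\bH_\mm$ and $H^*(\mc M_O)_\mm$ agree near $O$. Thus $A_\psi$ is a quotient of $H^*(\mc M_O)_\mm|_{\mf s}$. Proposition \ref{prop-orbit} (a) gives $A^i_\psi=0$ for $i>0$.

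Now suppose that $A^i_\psi\neq0$. Since $A_\psi$ is a quotient of $\bH$, the $i$-th component of (\ref{eq-fiber}) is non-zero for some $j$ and some $W\in\on{Rep}(\Gd)$. So there is a non-zero $\Gamma$-equivariant map $H^j_W\to W_{\psi,j-i}$. The target is pure of weight $j-i$, by Lemma \ref{lem-discrete} (a). The source is a colimit of generic fibers of sheaves of weights at most $j$, by \cite{De}. Hence $i\ge0$.
\end{proof}

\sssec{}
By Lemmas \ref{lem-open} and \ref{lem-degree}, the second arrow of (\ref{eq-triangle}) induces a map of the form (\ref{eq-main}). By Lemma \ref{lem-closed}, it is injective for $j>b_\mm(W)$ and surjective for $j\ge b_\mm(W)$.

It remains to show that $A_\psi$ is finite-dimensional. For $j\ge b_\mm(W)$, the space $(A_\psi\otimes W_{\psi,j})^{S_\psi}$ is a quotient of $H^j_W/\mm H^j_W$, so it is finite-dimensional. As $S_\psi$ is finite, it suffices to find each irreducible representation $\varrho$ of $S_\psi$ in some $W_{\psi,j}$ with $j\ge b_\mm(W)$.

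Use the Killing form to view $h_\psi$ as a rational dominant weight. For $l$ sufficiently divisible, let $V_l$ be the irreducible representation of $\Gd$ with highest weight $lh_\psi$. Then $a_\psi(V_l)=l\|h_\psi\|^2$, whereas $a_{\psi'}(V_l)\le l\|h_\psi\|\,\|h_{\psi'}\|$ for every $\psi'$.

Fix a representation $W'$ of $\Gd$ which contains all irreducible representations of $S_\psi$, and put $W=V_l\otimes W'$. Then $\varrho$ occurs in $W_{\psi,j}$ for some $j\ge l\|h_\psi\|^2-a_\psi(W')$. There are finitely many nilpotent orbits, so Lemma \ref{lem-discrete} (b) gives $j>b_\mm(W)$ for large $l$. This completes the proof of Theorem \ref{thm-main}. \qed

\begin{proof}[Proof of Corollary \ref{cor-main}]
(a) If $j>a_\psi(W)$ for all $\psi\in\Psi(\mm)$, then (\ref{eq-main}) is bijective and its target is zero.

(b) The localization $(H^j_{I,W})_\mm$ is killed by $\mm$. By (ii) of \ref{sss-xue}, it is a finite-dimensional direct summand of $H^j_{I,W}$. It is stable under the whole Hecke algebra of level $N$, in which $\mb T$ is central. So it is Hecke-finite, and hence cuspidal by \cite[Proposition 6.0.1]{X1}. Each $W_{\psi,j}$ is semisimple under $\Gamma^I$, and it is pure of weight $j$ by Lemma \ref{lem-discrete} (a).

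(c) Here $\Psi(\mm)$ contains a discrete $\psi$ with $h_\psi$ trivial. By Lemma \ref{lem-discrete} (b), every element of $\Psi(\mm)$ is discrete and trivial on $SL_2$. So (\ref{eq-main}) is bijective for all $j$, and its target vanishes for $j\ne0$.
\end{proof}

\end{document}
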